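\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,urlcolor=blue]{hyperref}

\title{Bratteli diagrams, translation flows and weak mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\rad}{\operatorname{rad}}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{rmk}[defn]{Remark}

\begin{document}

\begin{abstract}
In \cite{LT} and \cite{PT}, translation surfaces of finite area and, usually, infinite genus are built from bi-infinite Bratteli diagrams. The diagram describes the flow in two directions. Here we study the other directions. On an arbitrary translation surface of finite area, we show that in almost every direction where the flow is defined, either the Teichm\"uller deformation collapses at a definite rate, or the flow is ergodic and all its eigenfunctions come from affine maps to the circle. This extends the weak mixing theorem of Arana-Herrera, Chaika and Forni from compact surfaces to explicit classes of infinite genus, including all polygon gluings whose $k$th side has length $O(e^{-ck^2})$. Every strongly simple diagram of finite rank can be telescoped and ordered so that its surface is weakly mixing in almost every direction. The proof uses no moduli space.
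\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{intro}

Two theorems describe the straight-line flow in a typical direction on a given compact translation surface. Kerckhoff, Masur and Smillie \cite{KMS} showed that it is uniquely ergodic. Following work of Avila and Forni \cite{AF} and of Avila and Delecroix \cite{AD}, Arana-Herrera, Chaika and Forni \cite{ACF} showed that it is weakly mixing, unless the surface has an affine map onto the circle. Both proofs take place in a finite-dimensional moduli space, and the second depends on the rigidity theorems of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}.

Lindsey and Trevi\~no \cite{LT} produced a large supply of surfaces of finite area and infinite genus from bi-infinite ordered Bratteli diagrams. Putnam and Trevi\~no \cite{PT} rebuilt these surfaces from the path space of the diagram and computed the $K$-theory of their foliation algebras. One of their aims was to find what should replace, in infinite genus, the homological invariants that govern flows on compact surfaces.

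The diagram records the horizontal and vertical flows, and these can be almost anything \cite{AOW,LT}. It gives no direct information about the other directions. For those, there is a criterion for ergodicity due to Trevi\~no \cite{Tr}, which extends that of Masur \cite{Ma}, and there is the work of Hooper \cite{Ho} on directions renormalized by affine symmetries. Fougeron and Schmidhuber \cite{FS} have recently proved that certain infinite interval exchanges are uniquely ergodic for a residual set of lengths. They describe the basic obstacle: the Teichm\"uller deformation magnifies exactly the small handles that one would like to ignore. We know of no published theorem giving weak mixing in almost every direction on an explicit surface of infinite genus. Our goal is to prove one.

The main result, Theorem \ref{eig:main}, applies to every translation surface $S$ of finite area. Fix a direction and deform $S$ for time $t$ along the Teichm\"uller ray in that direction. Let $R_\delta(t)\le 1$ be the largest radius such that a proportion $\delta$ of the points are centres of immersed flat discs of that radius. Suppose that the flow in this direction is defined almost everywhere, and that
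\begin{equation}
\label{eq:intro}
\int_0^\infty R_\delta(t)^4\,dt=\infty\qquad\text{for some }\delta>0 .
\end{equation}
We prove that, \emph{apart from a null set of such directions, the flow is ergodic and every eigenfunction is a multiple of an affine map to the circle.} In particular, the flow is weakly mixing if and only if the periods of $S$ are dense in the plane.

Condition \eqref{eq:intro} places no restriction on short curves, and it does not ask that the large discs be joined to one another. It holds if a single embedded disc of fixed size reappears along the ray. It holds in \emph{every} direction if the $\varepsilon$-neighbourhood of the singularities has area $O(\varepsilon^2\sqrt{\log(1/\varepsilon)})$. For a compact surface this area is $O(\varepsilon^2)$, so the theorem of \cite{ACF} is a special case.

The idea can be seen on the flat torus. Suppose that, for each slope $\theta$, we have a function $F_\theta$ annihilated by $\partial_y+\theta\partial_x$, and pretend that it is smooth. Integration by parts shows that $\partial_xF_\theta$ and $\partial_xF_{\theta'}$ are orthogonal when $\theta\ne\theta'$. The integral of a continuum of mutually orthogonal vectors is zero. Hence $\int F_\theta\,d\theta$, taken over any set of slopes, does not depend on $x$, and $F_\theta$ is constant for almost every $\theta$.

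On a general surface, an invariant function has to be smoothed before it can be differentiated, and it has to be cut off near the singularities before it can be smoothed. Orthogonality then fails, but the error is controlled by the Hilbert transform in $\theta$. If we smooth at scale $2^{-j}$, using flat rectangles of area $a_j$, the error is of order $1/a_j$. This is never small. However, the errors made at different scales are almost orthogonal. Averaging over scales brings the error down to $(\sum_j a_j^2)^{-1/2}$, and \eqref{eq:intro} ensures that this sum diverges.

Several ingredients are borrowed. The integration by parts is the commutation identity used by Forni \cite{Fo} on compact translation surfaces; see also Forni and Moll \cite{FM} for its use across all directions at once. Its combination with the Hilbert transform is a flat version of the commutator formula of Pestov and Uhlmann \cite{PU}. That averages over directions are more regular than the functions averaged is the principle of velocity averaging \cite{GLPS}. Two recent preprints \cite{OA1,OA2} prove ergodicity and weak mixing for all irrational triangular billiards, where there are finitely many singular points. We have not compared our proof with theirs, and we claim no novelty for surfaces with finitely many singular points.

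In section \ref{surf}, we fix terminology and restate \eqref{eq:intro} in terms of rectangles. Section \ref{local} describes the smoothing, and section \ref{energy} proves the inequality that controls it. In section \ref{inv}, we average over scales. Applying the result to $S$ and to $S\times S$ gives the main theorem in section \ref{eig}.

The remaining sections verify the hypothesis. Section \ref{sing} does this in terms of the size of the singular set, and treats polygons with infinitely many sides and infinite interval exchanges. In section \ref{BD}, we express the hypothesis through the failure of the two successor maps of a diagram to commute, which is how singular points are detected in \cite{PT}. We then show that every strongly simple diagram of finite rank, once telescoped and suitably ordered, has a surface that is weakly mixing in almost every direction. Section \ref{Cha} works out the diagrams with one vertex, and section \ref{finite} returns to compact surfaces.

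Our results fall short of the whole problem in two ways. We prove ergodicity of area, not unique ergodicity. Also, our condition on the singular set fails for Chamanara's original surface, where the area above is of order $\varepsilon^2\log(1/\varepsilon)$; see Remark \ref{Cha:gap}.

\textbf{A reader's guide:}
\begin{itemize}
\item \textbf{Readers from Teichm\"uller dynamics} will find the whole proof in sections \ref{surf}--\ref{eig} and its geometric consequences in sections \ref{sing} and \ref{finite}. These make no use of diagrams.
\item \textbf{Readers from operator algebras} may prefer to read section \ref{surf} and the statements in section \ref{sing}, and then go to sections \ref{BD} and \ref{Cha}.
\end{itemize}

\section{Translation surfaces: flows and characters}
\label{surf}

In this section, we define the surfaces, their obvious eigenfunctions, and the directions to which our theorem applies. Singular points are never regarded as points of the surface, and nothing is assumed about them.

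\begin{defn}
A \emph{translation surface} is a connected surface $S$ with an atlas whose transition maps are locally translations. We always assume that $S$ has finite area, and we let $m$ be the area, normalized so that $m(S)=1$.

For $p$ in $S$ and $v$ in $\R^2$, we write $p+v$ for the endpoint of the straight segment which starts at $p$ and has displacement $v$, if there is one. A vector $v\ne0$ is \emph{complete} if, for almost every $p$, the point $p+tv$ is defined for all real $t$.
\end{defn}

The set of pairs $(p,v)$ for which $p+v$ is defined is open. The map $p\mapsto p+v$ is a measure-preserving bijection from its domain onto the domain of $p\mapsto p-v$. So a complete vector defines a measure-preserving flow. Completeness, ergodicity and the set of eigenfunctions depend only on the line spanned by $v$, which we call its \emph{direction}.

\begin{defn}
The \emph{period group} $\Lambda\subseteq\R^2$ of $S$ consists of the displacements $\int_\gamma(dx,dy)$ of closed curves $\gamma$. A \emph{character} of $S$ is a smooth function $c:S\to\T$ for which there is $\xi$ in $\R^2$ with
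\[
dc=2\pi i\,(\xi_1dx+\xi_2dy)\,c .
\]
We let $\mathcal K$ be the closed span of the characters in $L^2(S)$.
\end{defn}

The characters form a group under multiplication. A given $\xi$ occurs if and only if $\xi\cdot\Lambda\subseteq\Z$, so there is a non-constant character if and only if $\Lambda$ is not dense. Since $c(p+tv)=e^{2\pi it\,\xi\cdot v}c(p)$, a character is an eigenfunction in every complete direction. Thus, if $\Lambda$ is not dense, no direction is weakly mixing.

\begin{defn}
Let $Q\subseteq\R^2$ be a compact convex set containing $0$. We say that $Q$ \emph{fits} at $p$ if $p+v$ is defined for all $v$ in $Q$. We let $S[Q]$ be the open set of points at which $Q$ fits. We let $\rad(p)$ be the supremum of the radii of the discs about $0$ which fit at $p$.
\end{defn}

The map $v\mapsto p+v$ need not be injective. On its domain, which is open and star-shaped, it is a translation in charts, so it takes segments to straight segments. Therefore
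\begin{equation}
\label{eq:assoc}
(p+v)+w=p+(v+w)\qquad\text{if }p\in S[Q]\text{ and }v,\,v+w\in Q .
\end{equation}

For a unit vector $v$, let $Q(v,b,T)$ be the rectangle $\{xv^\perp+\tau v\mid |x|\le b,\ |\tau|\le T\}$.

\begin{defn}
\label{surf:thick}
For $0<\delta<1$ and $j\ge0$, let
\[
a_j(v,\delta)=\sup\bigl\{a\in(0,1]\bigm| m\bigl(S[Q(v,2^{-j},2^ja)]\bigr)\ge\delta\bigr\},
\]
where $\sup\emptyset=0$. The direction of $v$ is \emph{thick} if $\sum_ja_j(v,\delta)^2=\infty$ for some $\delta$.
\end{defn}

Let $g_tS$ be the surface obtained from $S$ by contracting $v$ by $e^{-t}$ and expanding $v^\perp$ by $e^t$ in every chart. Let $R_\delta(t)$ be the supremum of those $R\le1$ for which the disc of radius $R$ fits on a subset of $g_tS$ of measure at least $\delta$. It is positive, and its logarithm is a $1$-Lipschitz function of $t$.

\begin{prop}
\label{surf:teich}
If $\int_0^\infty R_\delta(t)^4\,dt=\infty$ for some $\delta$, then the direction of $v$ is thick. This holds if there are $R>0$ and $t_n\to\infty$ such that every $g_{t_n}S$ contains an embedded flat disc of radius $R$.
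\end{prop}

\begin{proof}
Write $a_j=a_j(v,\delta)$. Let $t\ge0$ and $R=R_\delta(t)$. The rectangle $Q(v,Re^{-t}/4,Re^t/4)$ fits on a subset of $S$ of measure at least $\delta$. Let $j=j(t)$ be the integer with
\[
4\cdot2^{-j}e^t\le R<8\cdot 2^{-j}e^t .
\]
Then $a_j\ge2^{-j}Re^t/4\ge(2^{-j}e^t)^2$. Hence, for each $j$,
\[
\int_{j(t)=j}R_\delta(t)^4\,dt\le 8^4\int_{(2^{-j}e^t)^2\le a_j}(2^{-j}e^t)^4\,dt=\frac{8^4}{4}\,a_j^2 .
\]
Summing over $j$ proves the first statement. In the second, the disc of radius $R/3$ fits at every point of the concentric disc of radius $R/3$. So, for a suitable $\delta$, the function $R_\delta$ is bounded below on the union of the intervals $[t_n,t_n+1]$.
\end{proof}

\section{Local translations}
\label{local}

The plane does not act on $S$, but small translations do act on functions which vanish near the singularities. In this section, we turn an invariant function into one of this kind.

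From now until the end of section \ref{inv}, we assume that $e=(1,0)$ is complete, and we put $e_\theta=(\theta,1)$. We also fix $k\ge1$ and let $M=S^k$, with the product measure. Translations act diagonally:
\[
(p_1,\dots,p_k)+v=(p_1+v,\dots,p_k+v).
\]
We put $M[Q]=S[Q]^k$, so that \eqref{eq:assoc} holds in $M$.

For $u$ in $L^2(M)$, let $(U_vu)(p)=u(p+v)$ when $p+v$ is defined, and $0$ otherwise. Then $\|U_v\|\le1$ and $U_v^*=U_{-v}$. If $v$ is complete, $t\mapsto U_{tv}$ is a strongly continuous unitary group, and we call its fixed vectors \emph{$v$-invariant}. We let $X$ be the generator of $t\mapsto U_{te}$. We say that $u$ is \emph{carried} by a set if it vanishes almost everywhere off that set.

\begin{lemma}
\label{local:comp}
Let $Q=-Q$ be compact and convex, and let $u$ be carried by $M[Q]$.
\begin{enumerate}
\item If $w$ is in $Q$, then $U_wu$ is carried by $M[Q+w]$.
\item If $w$ and $v+w$ are in $Q$, then $U_vU_wu=U_{v+w}u$.
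\end{enumerate}
\end{lemma}

\begin{proof}
The function $U_wu$ takes the value $u(q)$ at $q-w$, for $q$ in $M[Q]$, and vanishes elsewhere. By \eqref{eq:assoc}, $Q+w$ fits at $q-w$. Likewise, $U_vU_wu$ takes the value $u(q)$ at $(q-w)-v$, and $U_{v+w}u$ takes it at $q-(v+w)$. By \eqref{eq:assoc}, these two points are defined and equal.
\end{proof}

\begin{defn}
A function $u$ in $L^2(M)$ is \emph{regular} if it is carried by $M[D]$, for some disc $D$ about $0$ of positive radius, and the map $v\mapsto U_vu$ from $\R^2$ to $L^2(M)$ is differentiable at $0$. We write $\partial_vu$ for the derivative along $v$.
\end{defn}

The regular functions form a vector space, and $\partial_vu$ is linear in $v$. A regular function lies in the domain of $X$, with $Xu=\partial_eu$.

\begin{lemma}
\label{local:sym}
If $u$ and $u'$ are regular, then $\langle\partial_vu,\partial_wu'\rangle=\langle\partial_wu,\partial_vu'\rangle$ for all $v,w$ in $\R^2$.
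\end{lemma}

\begin{proof}
For small $t$, Lemma \ref{local:comp} gives
\[
(U_{-tw}-1)(U_{tv}-1)u=(U_{tv}-1)(U_{-tw}-1)u .
\]
Taking the inner product with $u'$, we obtain
\[
\langle(U_{tv}-1)u,(U_{tw}-1)u'\rangle=\langle(U_{-tw}-1)u,(U_{-tv}-1)u'\rangle .
\]
Divide by $t^2$ and let $t\to0$.
\end{proof}

We always smooth in the horizontal direction, so that the smoothing does not depend on $\theta$. Fix a smooth, even function $\kappa\ge0$, supported in $[-1,1]$, with integral $1$. For $b>0$, define
\[
K_b=\int\kappa(x)\,U_{bxe}\,dx,\qquad L_b=-\int\kappa'(x)\,U_{bxe}\,dx .
\]
The operator $K_b$ is self-adjoint, is a contraction on both $L^2$ and $L^\infty$, and tends strongly to the identity as $b\to0$. The map $x\mapsto U_{xe}K_b$ is differentiable in norm. We have $bXK_b=L_b$, and $bK_bX=L_b$ on the domain of $X$.

\begin{lemma}
\label{local:LP}
There is a constant $C_0$, depending only on $\kappa$, such that
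\[
\sum_{j\in\Z}\|L_{2^{-j}}u\|^2\le C_0^2\|u\|^2\qquad\text{for all }u\text{ in }L^2(M).
\]
\end{lemma}

\begin{proof}
By the spectral theorem, we may suppose that $U_{xe}$ is multiplication by $e^{ix\zeta}$. Then $L_b$ is multiplication by $ib\zeta\hat\kappa(b\zeta)$. The function $\zeta\hat\kappa(\zeta)$ vanishes at $0$ and is a Schwartz function, so $\sum_j|2^{-j}\zeta\hat\kappa(2^{-j}\zeta)|^2$ is bounded.
\end{proof}

Let $P(\theta,b,T)$ be the parallelogram $\{xe+\tau e_\theta\mid|x|\le b,\ |\tau|\le T\}$.

\begin{prop}
\label{local:smooth}
Let $e_\theta$ be complete, let $b,T>0$, and put $A=M[P(\theta,2b,2T)]$. Define
\[
\chi=\frac1{2T}\int_{-T}^TU_{\tau e_\theta}1_A\,d\tau,\qquad
\chi'=\frac{1}{2T}\bigl(U_{Te_\theta}1_A-U_{-Te_\theta}1_A\bigr).
\]
\begin{enumerate}
\item We have $0\le\chi\le1$ and $|\chi'|\le1/T$, and the integral of $\chi$ is the measure of $A$. The map $\tau\mapsto U_{\tau e_\theta}\chi$ has derivative $U_{\tau e_\theta}\chi'$.
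\item If $F$ is bounded and $e_\theta$-invariant, then $G=K_b(\chi F)$ is regular and $\partial_{e_\theta}G=K_b(\chi'F)$.
\end{enumerate}
\end{prop}

\begin{proof}
The first part follows from the definitions. For the second, put $u=\chi F$. By part 1 of Lemma \ref{local:comp}, $u$ is carried by $M[P(\theta,2b,T)]$, and then $G$ is carried by $M[P(\theta,b,T)]$. This parallelogram contains a disc about $0$.

If $|x|,|x'|\le b$ and $|\tau|\le T$, two applications of part 2 of the same lemma give
\[
U_{xe+\tau e_\theta}U_{x'e}u=U_{(x+x')e+\tau e_\theta}u=U_{(x+x')e}U_{\tau e_\theta}u .
\]
Integrating in $x'$ and using the invariance of $F$, we find
\[
U_{xe+\tau e_\theta}G=(U_{xe}K_b)\bigl(F\,U_{\tau e_\theta}\chi\bigr).
\]
The operator on the right is differentiable in norm as a function of $x$, and the vector is differentiable as a function of $\tau$. So the left side is differentiable in $(x,\tau)$ at $0$, with the stated derivative in $\tau$.
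\end{proof}

\section{An energy inequality}
\label{energy}

We now consider a family of regular functions, one for each slope, and bound the horizontal derivative of its average.

Let $E\subseteq\R$ be a bounded Borel set, with Lebesgue measure $|E|$. We write $\langle\cdot,\cdot\rangle_E$ and $\|\cdot\|_E$ for the inner product and norm of $L^2(E;L^2(M))=L^2(E\times M)$. On this space, we have the truncated Hilbert transforms
\[
(H_\varepsilon u)_\theta=\int_{\theta'\in E,\ |\theta-\theta'|>\varepsilon}\frac{u_{\theta'}}{\theta-\theta'}\,d\theta' .
\]
By Plancherel's theorem, their norms are at most $\pi$. They commute with every bounded operator on $L^2(M)$.

\begin{lemma}
\label{energy:id}
For each $\theta$ in $E$, let $G_\theta$ be regular, and put $g_\theta=\partial_eG_\theta$ and $d_\theta=\partial_{e_\theta}G_\theta$. Suppose that $G$, $g$ and $d$ belong to $L^2(E\times M)$. Then $\int_EG_\theta\,d\theta$ is in the domain of $X$ and
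\[
\Bigl\|X\int_EG_\theta\,d\theta\Bigr\|^2=\lim_{\varepsilon\to0}2\operatorname{Re}\langle d,H_\varepsilon g\rangle_E .
\]
\end{lemma}

\begin{proof}
As $X$ is closed, $X\int_EG_\theta\,d\theta=\int_Eg_\theta\,d\theta$. Lemma \ref{local:sym} gives
\[
\langle\partial_{e_{\theta'}}G_\theta,g_{\theta'}\rangle=\langle g_\theta,d_{\theta'}\rangle .
\]
Since $e_{\theta'}=e_\theta-(\theta-\theta')e$, this says that
\[
(\theta-\theta')\langle g_\theta,g_{\theta'}\rangle=\langle d_\theta,g_{\theta'}\rangle-\langle g_\theta,d_{\theta'}\rangle .
\]
Divide by $\theta-\theta'$ and integrate over the pairs in $E\times E$ with $|\theta-\theta'|>\varepsilon$. The right side becomes $\langle d,H_\varepsilon g\rangle_E+\langle H_\varepsilon g,d\rangle_E$. The left side tends to $\|\int_Eg_\theta\,d\theta\|^2$ by dominated convergence.
\end{proof}

The right side of this identity still contains a derivative of $G$. When $d$ is a sum of terms smoothed at different scales, Lemma \ref{local:LP} removes it.

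\begin{prop}
\label{energy:ineq}
In Lemma \ref{energy:id}, suppose that $d=\sum_jK_{2^{-j}}f_j$ is a finite sum, with each $f_j$ in $L^2(E\times M)$. Then
\[
\Bigl\|X\int_EG_\theta\,d\theta\Bigr\|^2\le2\pi C_0\,\|G\|_E\Bigl(\sum_j4^j\|f_j\|_E^2\Bigr)^{1/2}.
\]
\end{prop}

\begin{proof}
We have $K_{2^{-j}}g=2^jL_{2^{-j}}G$. As $K_{2^{-j}}$ is self-adjoint and commutes with $H_\varepsilon$,
\[
|\langle d,H_\varepsilon g\rangle_E|
=\Bigl|\sum_j2^j\langle f_j,H_\varepsilon L_{2^{-j}}G\rangle_E\Bigr|
\le\pi\sum_j2^j\|f_j\|_E\,\|L_{2^{-j}}G\|_E .
\]
Now apply the Cauchy--Schwarz inequality in $j$, followed by Lemma \ref{local:LP}.
\end{proof}

\section{Invariant functions}
\label{inv}

In this section, we show that in almost every thick direction, an invariant function is also horizontally invariant on a definite part of $M$.

We first pass from rectangles to parallelograms. Fix $0<\delta<1$. For $j\ge1$, let $\alpha_j(\theta)$ be the largest $\alpha$ in $\{1,\frac12,\frac14,\dots\}$ such that
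\[
m\bigl(S[P(\theta,2^{1-j},2^{j+1}\alpha)]\bigr)\ge\delta,
\]
or $0$ if there is none. For fixed $b$ and $T$, the set of $(p,\theta)$ such that $P(\theta,b,T)$ fits at $p$ is open. So $\alpha_j$ is a Borel function. In the same way, the set of $\theta$ with $e_\theta$ complete is Borel.

\begin{defn}
We let $\Theta_\delta$ be the Borel set of all $\theta$ such that $e_\theta$ is complete and $\sum_j\alpha_j(\theta)^2=\infty$.
\end{defn}

\begin{lemma}
\label{inv:shear}
If the direction of $e_\theta$ is complete and thick, then $\theta$ is in $\Theta_\delta$ for all sufficiently small $\delta$.
\end{lemma}

\begin{proof}
Let $v=e_\theta/|e_\theta|$. We have $P(\theta,b,T)\subseteq Q(v,b,b+|e_\theta|T)$. So $\alpha$ satisfies the inequality defining $\alpha_j(\theta)$ whenever $4^{1-j}+4|e_\theta|\alpha<a_{j-1}(v,\delta)$. From the maximality of $\alpha_j(\theta)$, we obtain
\[
a_{j-1}(v,\delta)\le4^{1-j}+8|e_\theta|\alpha_j(\theta),
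\]
which also holds when $\alpha_j(\theta)$ is $0$ or $1$. The conclusion follows, since $a_{j-1}(v,\delta)$ can only increase as $\delta$ decreases.
\end{proof}

\begin{thm}
\label{inv:main}
For almost every $\theta$ in $\Theta_\delta$, there is a measurable function $\rho_\theta:M\to[0,1]$ with the following properties.
\begin{enumerate}
\item The integral of $\rho_\theta$ is at least $\delta^k$.
\item The function $\rho_\theta$ is $e_\theta$-invariant.
\item If $F$ in $L^2(M)$ is $e_\theta$-invariant, then $\rho_\theta F$ is $e$-invariant.
\end{enumerate}
\end{thm}

\begin{proof}
It suffices to treat a bounded Borel subset $E$ of $\Theta_\delta$. For each $n\ge1$, choose $J_n$ so large that the set $E_n$ of those $\theta$ in $E$ with
\[
Z_n(\theta)=\sum_{j=n}^{J_n}\alpha_j(\theta)^2\ge n
\]
satisfies $|E\setminus E_n|\le1/n$. For $\theta$ in $E_n$, all sums below run over the $j$ with $n\le j\le J_n$ and $\alpha_j(\theta)>0$. For $\theta$ in $E\setminus E_n$, they are empty. Define the weights $c^n_j(\theta)=\alpha_j(\theta)^2/Z_n(\theta)$. On $E_n$, we have
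\begin{equation}
\label{eq:weights}
\sum_jc_j^n(\theta)=1,\qquad\sum_j\frac{c^n_j(\theta)^2}{\alpha_j(\theta)^2}=\frac1{Z_n(\theta)}\le\frac1n .
\end{equation}

Let $\chi_{j,\theta}$ and $\chi'_{j,\theta}$ be the functions of Proposition \ref{local:smooth} for $b=2^{-j}$ and $T=2^j\alpha_j(\theta)$. They are jointly measurable in $\theta$ and the point of $M$, and
\begin{equation}
\label{eq:cut}
\int_M\chi_{j,\theta}\ge\delta^k,\qquad|\chi'_{j,\theta}|\le\frac{2^{-j}}{\alpha_j(\theta)} .
\end{equation}
Put $\rho^n_\theta=\sum_jc^n_j(\theta)\chi_{j,\theta}$, so that $0\le\rho^n\le1$. We pass to a subsequence along which $\rho^n$ converges weakly in $L^2(E\times M)$, and we let $\rho$ be the limit. Then $0\le\rho\le1$.

The first property follows from \eqref{eq:cut} and $|E\setminus E_n|\to0$. For the second, \eqref{eq:weights}, \eqref{eq:cut} and the Cauchy--Schwarz inequality give
\[
\|U_{\tau e_\theta}\rho^n_\theta-\rho^n_\theta\|\le|\tau|\sum_j\frac{2^{-j}c^n_j(\theta)}{\alpha_j(\theta)}\le\frac{|\tau|}{\sqrt n}.
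\]
For fixed $\tau$, the family $(U_{\tau e_\theta})_{\theta\in E}$ defines a bounded operator on $L^2(E\times M)$, which therefore fixes $\rho$. Applying this to all rational $\tau$ proves the second property.

We turn to the third. Let $w$ be a measurable function on $M$ with $|w|\le1$, and let $F_\theta$ be its orthogonal projection onto the $e_\theta$-invariant functions. By the mean ergodic theorem, $|F_\theta|\le1$ and $F_\theta$ depends measurably on $\theta$. Let $E'\subseteq E$ be Borel and define
\[
G^n_\theta=1_{E'}(\theta)\sum_jc^n_j(\theta)\,K_{2^{-j}}(\chi_{j,\theta}F_\theta),\qquad W_n=\int_EG^n_\theta\,d\theta .
\]
By Proposition \ref{local:smooth}, $G^n_\theta$ is regular and
\[
\partial_{e_\theta}G^n_\theta=\sum_jK_{2^{-j}}f_{j,\theta},\qquad
f_{j,\theta}=1_{E'}(\theta)\,c^n_j(\theta)\,\chi'_{j,\theta}F_\theta .
\]
We set $f_{j,\theta}=0$ when $j$ does not occur in the sum for $\theta$. We have $|G^n_\theta|\le1$ and $\|\partial_eG^n_\theta\|\le2^{J_n}\|\kappa'\|_{L^1}$. By \eqref{eq:weights} and \eqref{eq:cut}, $\sum_j4^j\|f_{j,\theta}\|^2\le1/n$ for every $\theta$. So Proposition \ref{energy:ineq} applies, and
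\begin{equation}
\label{eq:small}
\|XW_n\|^2\le\frac{2\pi C_0|E|}{\sqrt n}.
\end{equation}

On the other hand, for any $u$ in $L^2(M)$, the self-adjointness of $K_b$ gives
\[
\Bigl|\langle W_n,u\rangle-\int_{E'}\langle\rho^n_\theta F_\theta,u\rangle\,d\theta\Bigr|\le|E|\,\sup_{j\ge n}\|K_{2^{-j}}u-u\|,
\]
which tends to $0$. So, along our subsequence, $W_n$ converges weakly to $W=\int_{E'}\rho_\theta F_\theta\,d\theta$. Since $\|U_{xe}W_n-W_n\|\le|x|\,\|XW_n\|$, it follows from \eqref{eq:small} that $W$ is $e$-invariant. As $E'$ was arbitrary, $\rho_\theta F_\theta$ is $e$-invariant for almost every $\theta$.

Finally, $\rho$ was chosen independently of $w$. Let $w$ run over a countable set with dense span in $L^2(M)$. For every $\theta$, the resulting functions $F_\theta$ have dense span in the $e_\theta$-invariant functions. Multiplication by $\rho_\theta$ is bounded, so the third property holds for almost every $\theta$.
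\end{proof}

\section{Eigenfunctions}
\label{eig}

An eigenvalue could vary with the direction in a very irregular way. We avoid this difficulty by the usual device of passing to $S\times S$, where an eigenfunction gives an invariant function. That function is then read as the kernel of a compact operator.

\begin{lemma}
\label{eig:compact}
Let $v$ and $w$ be linearly independent complete vectors.
\begin{enumerate}
\item A function in $L^2(S)$ which is both $v$-invariant and $w$-invariant is constant.
\item If a compact operator $A$ on $L^2(S)$ commutes with all $U_{tv}$ and $U_{tw}$, then its range is contained in $\mathcal K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pairing with smooth functions of compact support shows that, on its domain, the generator of $U_{tv}$ is the derivative along $v$ in the sense of distributions. The same holds for $w$. A function as in the first part thus has zero gradient, and $S$ is connected.

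For the second part, the closure of the range of $A$ is the sum of the eigenspaces of $AA^*$ with positive eigenvalue. Let $\mathcal V$ be one of these. It is finite-dimensional and invariant under both unitary groups, so both generators are defined on $\mathcal V$ and map it to itself. Hence an element of $\mathcal V$ has derivatives of all orders in $L^2$, and is smooth. The two generators therefore commute on $\mathcal V$. As they are skew-adjoint, $\mathcal V$ has a basis of common eigenvectors with imaginary eigenvalues. Each of these satisfies $du=2\pi i(\xi_1dx+\xi_2dy)u$ for some $\xi$ in $\R^2$. So it has constant modulus and is a multiple of a character.
\end{proof}

We can now prove the main result.

\begin{thm}
\label{eig:main}
Let $S$ be any translation surface of finite area. There is a null set of directions outside of which the following holds. If a direction is complete and thick, then the flow in that direction is ergodic and each of its eigenfunctions is a multiple of a character. In particular, this flow is weakly mixing if and only if $\Lambda$ is dense in $\R^2$.
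\end{thm}

\begin{proof}
If no direction is complete, there is nothing to prove. Otherwise, after a rotation, we may assume that $e$ is complete. By Lemma \ref{inv:shear}, it suffices to fix a rational $\delta$ and consider a $\theta$ in $\Theta_\delta$ for which the conclusion of Theorem \ref{inv:main} holds with both $k=1$ and $k=2$.

First let $k=1$. Taking $F=1$, we see that $\rho_\theta$ is both $e$-invariant and $e_\theta$-invariant. By Lemma \ref{eig:compact}, it is a constant, and this constant is at least $\delta$. So every $e_\theta$-invariant function is $e$-invariant, and hence constant. This is ergodicity.

Now let $k=2$ and let $f$ be an eigenfunction. By ergodicity, we may assume that $|f|=1$. The function $f(p)\overline{f(q)}$ on $S\times S$ is $e_\theta$-invariant. By Theorem \ref{inv:main}, each of the kernels
\[
\rho_\theta(p,q),\qquad\rho_\theta(p,q)f(p)\overline{f(q)}
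\]
is both $e$-invariant and $e_\theta$-invariant. So the Hilbert--Schmidt operators $A$ and $A_f$ which they define commute with both unitary groups. By Lemma \ref{eig:compact}, their ranges lie in $\mathcal K$. As $\rho_\theta\ne0$, we may choose $u_0$ with $u=Au_0\ne0$. Then $fu=A_f(fu_0)$, so both $u$ and $fu$ are non-zero elements of $\mathcal K$.

If $f$ were orthogonal to every character, then $f\mathcal K$ would be orthogonal to $\mathcal K$, because the characters form a group. This is not so. Hence $\langle f,c\rangle\ne0$ for some character $c$. The eigenfunctions $f$ and $c$ then have the same eigenvalue, and $f\bar c$ is constant by ergodicity.
\end{proof}

\begin{rmk}
The null set cannot be removed. As we will see, every direction on a compact surface is thick, including those which are not ergodic. This is the price of asking for nothing about how the large rectangles are connected, in contrast with the criteria of \cite{Ma,Tr}.
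\end{rmk}

\section{Singular points}
\label{sing}

We next give a condition on the surface itself under which every direction is complete and thick. Define
\[
V(\varepsilon)=m\{p\in S\mid\rad(p)\le\varepsilon\}.
\]
This is the area of the $\varepsilon$-neighbourhood of the singularities, and it tends to $0$ with $\varepsilon$.

\begin{defn}
\label{sing:sparse}
The surface $S$ has \emph{sparse singularities} if
\[
\sum_{j\ge1}\bigl(1+4^jV(2^{-j})\bigr)^{-2}=\infty .
\]
\end{defn}

For example, this holds if $V(\varepsilon)=O(\varepsilon^2\sqrt{\log(1/\varepsilon)})$.

\begin{lemma}
\label{sing:tube}
For every unit vector $v$ and all $b,T>0$, the complement of $S[Q(v,b,T)]$ has measure at most $(2T/b+3)V(2b)$.
\end{lemma}

\begin{proof}
Discard the points $p$ such that, for some integer $i$ with $|i|\le T/b+1$, the point $p+ibv$ is defined and $\rad(p+ibv)\le2b$. Their measure is at most $(2T/b+3)V(2b)$. Let $p$ be any other point. By induction on $|i|$, all the points $p+ibv$ are defined.

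Let $D_i$ be the open disc of radius $2b$ about $ibv$, and define $\Phi_i(y)=(p+ibv)+(y-ibv)$ for $y$ in $D_i$. By \eqref{eq:assoc}, $\Phi_i=\Phi_{i+1}$ on $D_i\cap D_{i+1}$. A point lying in two of the discs lies in all those between them. So the $\Phi_i$ combine to give a single map, which is a translation in charts and sends $0$ to $p$. Its domain contains the convex set $Q(v,b,T)$, which therefore fits at $p$.
\end{proof}

\begin{thm}
\label{sing:main}
Suppose that $S$ has sparse singularities. Then every direction is complete and thick. In almost every direction, the flow is ergodic and its eigenfunctions are the multiples of the characters. Moreover, the following are equivalent:
\begin{enumerate}
\item the flow is weakly mixing in almost every direction;
\item the flow is weakly mixing in some direction;
\item the period group is dense in $\R^2$.
\end{enumerate}
\end{thm}

\begin{proof}
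Put $N_j=1+4^jV(2^{-j})$, let $v$ be a unit vector, and apply Lemma \ref{sing:tube} with $b=2^{-j-1}$. Since $\sum_jN_j^{-2}$ diverges, $V(2^{-j})\le j4^{-j}$ for infinitely many $j$. For fixed $T$, the bound in the lemma tends to $0$ along these $j$. So $v$ is complete.

Now take $T=2^{j+1}/(32N_j)$. The bound is then at most $\frac14+3V(2^{-j})$, which is less than $\frac12$ for large $j$. Thus $a_{j+1}(v,\frac12)\ge1/(32N_j)$ for large $j$, and the direction is thick.

The remaining statements follow from Theorem \ref{eig:main} and the fact that a non-constant character prevents weak mixing in every direction.
\end{proof}

Most examples are presented by gluing polygons. Let $\mathcal P$ be a finite disjoint union of compact convex polygons. Let $\mathcal W$ be a relatively open subset of $\partial\mathcal P$ containing no vertex. Suppose that $\mathcal W$ has an involution which is locally a translation and reverses the outward normal. The components of $\mathcal W$ are called \emph{sides}, and the involution pairs them by translations. We remove $\Sigma=\partial\mathcal P\setminus\mathcal W$ from $\mathcal P$ and identify paired sides. When the result is connected, it is a translation surface, which we call a \emph{polygon gluing}. We let $N(\varepsilon)$ be the least number of closed discs of radius $\varepsilon$ which cover $\Sigma$.

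\begin{prop}
\label{sing:poly}
A polygon gluing with $\sum_jN(2^{-j})^{-2}=\infty$ has sparse singularities. This holds, however the sides are arranged and paired, if $\Sigma$ has zero length and the $k$th longest side has length $O(e^{-ck^2})$ for some $c>0$.
\end{prop}

\begin{proof}
There is $0<\eta<1$, depending only on $\mathcal P$, such that a point on an edge at distance at least $l$ from the ends of that edge is at distance at least $\eta l$ from all other edges of its polygon. Put $C=1+3/\eta$. We claim that $\rad(p)>\varepsilon$ if $p$ is at distance more than $C\varepsilon$ from $\Sigma$.

This is clear if $p$ is more than $\varepsilon$ from $\partial\mathcal P$. Otherwise, take $q$ in $\partial\mathcal P$ within $\varepsilon$ of $p$. Then $q$ lies on a side, more than $3\varepsilon/\eta$ from its ends, and so does the point paired with $q$. The open half-discs of radius $3\varepsilon$ about these two points lie in their polygons and are glued along their diameters. So $\rad(q)\ge3\varepsilon$ and $\rad(p)\ge2\varepsilon$, as claimed. It follows that $V(\varepsilon)=O(\varepsilon^2N(\varepsilon))$, which proves the first statement.

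For the second, removing the $n$ longest sides from $\partial\mathcal P$ leaves $O(n)$ connected sets, of total length $O(e^{-cn^2})$. Hence $N(2^{-j})=O(\sqrt j)$.
\end{proof}

The next consequence concerns compositions of an infinite interval exchange with a rotation. Maps of this kind were studied by Bruin and Lukina \cite{BL}.

\begin{cor}
\label{sing:iet}
Let $T$ be an exchange of countably many open intervals of total length $1$ in $[0,1]$, the $k$th of which has length $O(e^{-ck^2})$. For almost every $\theta$, the map $T_\theta(x)=T(x+\theta\bmod1)$ is ergodic. It is weakly mixing for almost every $\theta$, unless $e^{2\pi inx}$ is an eigenfunction of $T$ for some integer $n\ne0$.
\end{cor}

\begin{proof}
In the unit square, glue $(1,y)$ to $(0,y)$ and $(x,1)$ to $(Tx,0)$. This surface has sparse singularities, and its flow along $e_\theta$ is the suspension of $T_\theta$ with constant roof $1$. Let $\theta$ satisfy the conclusion of Theorem \ref{sing:main}. Then $T_\theta$ is ergodic.

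An eigenfunction $f$ of $T_\theta$ with eigenvalue $e^{2\pi i\lambda}$ gives the eigenfunction $e^{2\pi i\lambda y}f(x-\theta y\bmod 1)$ of the flow. This is a multiple of a character $e^{2\pi i(\xi_1x+\xi_2y)}$. The first gluing forces $\xi_1$ to be an integer, and so $f$ is a multiple of $e^{2\pi i\xi_1x}$. The second gluing says that $e^{2\pi i\xi_1x}$ is an eigenfunction of $T$.
\end{proof}

\section{Bratteli diagrams}
\label{BD}

We now return to the surfaces of \cite{LT,PT}, using the notation of the latter.

A bi-infinite Bratteli diagram $\B$ has finite non-empty sets of vertices $V_n$ and edges $E_n$, for $n$ in $\Z$, with surjections $s:E_n\to V_{n-1}$ and $r:E_n\to V_n$. We write $E_{m,n}$ for the set of paths from $V_m$ to $V_n$. The diagram has \emph{finite rank} if $\#V_n$ is bounded. It is \emph{strongly simple} if, for every $n$, there are levels before and after $n$ such that each of their vertices is joined to each vertex of $V_n$ by at least two paths. A \emph{state} is a pair of non-negative functions on the vertices, neither identically zero, with
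\[
\nu_r(v)=\sum_{r(e)=v}\nu_r(s(e)),\qquad\nu_s(v)=\sum_{s(e)=v}\nu_s(r(e)).
\]
We assume that $\B$ is strongly simple. Then both functions are positive, $\max_{V_n}\nu_s\to0$ and $\max_{V_{-n}}\nu_r\to0$ as $n\to\infty$.

An \emph{ordering} consists of a linear order $\le_s$ on each set of edges with a common source and a linear order $\le_r$ on each set of edges with a common range. Paths with a common source are compared in $\le_s$ at the first edge where they differ. Paths with a common range are compared in $\le_r$ at the last such edge. We write $S_s$ and $S_r$ for the two successor maps on $E_{m,n}$.

\begin{defn}
A path $p$ in $E_{m,n}$ is a \emph{break} unless $S_rS_s(p)$ and $S_sS_r(p)$ are both defined and are equal. We let $\beta(m,n)$ be the number of breaks in $E_{m,n}$.
\end{defn}

Breaks are the finite counterparts of the singular and extremal paths which are removed in sections 5 and 6 of \cite{PT}. Every $r$-maximal path is a break, so $\beta(m,n)\ge\#V_n$. Similarly, $\beta(m,n)\ge\#V_m$.

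We describe the surface $S_\B$ as a polygon gluing, following \cite{LT}. For each $v$ in $V_0$, take the rectangle $[0,\nu_r(v)]\times[0,\nu_s(v)]$. For $n\ge1$, divide $[0,\nu_s(v)]$ into intervals $I_p$ of length $\nu_s(r(p))$, one for each $p$ in $E_{0,n}$ with $s(p)=v$, arranged upwards in the order $\le_s$. If $p$ is not $r$-maximal, glue the interior of $I_p$ on the right edge of its rectangle to the interior of $I_{S_r(p)}$ on the left edge of its rectangle. If $p$ is not a break, then $I_p$ and $I_{S_s(p)}$ are glued by the same translation, and we glue their common endpoint too. These identifications are consistent as $n$ varies, since $S_r(pe)=S_r(p)e$ when $p$ is not $r$-maximal. The top and bottom edges are glued in the same way, using $E_{-n,0}$ and exchanging $r$ with $s$. The result is connected, because some vertex can be reached from all of $V_0$.

\begin{thm}
\label{BD:breaks}
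For $j\ge1$, choose positive integers $n_j$ and $n_j'$ such that $\nu_s\le2^{-j}$ on $V_{n_j}$ and $\nu_r\le2^{-j}$ on $V_{-n_j'}$. If
\[
\sum_j\bigl(\beta(0,n_j)+\beta(-n_j',0)\bigr)^{-2}=\infty,
\]
then $S_\B$ has sparse singularities, and so the conclusions of Theorem \ref{sing:main} hold for it.
\end{thm}

\begin{proof}
Let $n=n_j$. Group the paths of $E_{0,n}$ which are not $r$-maximal into maximal runs $p,S_s(p),\dots,S_s^l(p)$ in which no path but the last is a break. The last path of a run is a break, so there are at most $\beta(0,n)$ runs. The intervals of a run make up an interval whose interior is glued by a single translation.

Hence the part of $\Sigma$ on the vertical edges is covered by the endpoints of these intervals and of their images, together with the $I_p$ for which $p$ is $r$-maximal or $r$-minimal. These are at most $4\beta(0,n)+2\#V_n\le6\beta(0,n)$ sets, each of diameter at most $2^{-j}$. The horizontal edges are treated in the same way. Proposition \ref{sing:poly} now applies.
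\end{proof}

There is a natural class of orderings with few breaks. We call two edges \emph{parallel} if they have the same source and the same range.

\begin{defn}
An ordering is \emph{consecutive} if each class of parallel edges is an interval for both $\le_r$ and $\le_s$, and the two orders agree on it.
\end{defn}

Every diagram has a consecutive ordering: number the vertices, and number the edges within each class.

\begin{lemma}
\label{BD:count}
If the ordering is consecutive and $\#V_n\le d$ for all $n$, then $\beta(m,n)\le d+2d^2(n-m)$.
\end{lemma}

\begin{proof}
At most $d$ paths of $E_{m,n}$ are $r$-maximal. Let $p$ be any other, and let $p_i$ be its first edge which is not $r$-maximal. Suppose that some later edge is not $s$-maximal, and let $p_l$ be the last such. Then $S_r$ changes only edges up to the $i$th, and $S_s$ changes only edges from the $l$th on. So they commute at $p$.

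Otherwise, $p$ consists of an $r$-maximal path, the edge $p_i$ and an $s$-maximal path, and it is determined by $p_i$. Suppose that $p_i$ is not one of the last two edges in its parallel class, and let $e'$ and $e''$ be the next two. Then both $S_rS_s(p)$ and $S_sS_r(p)$ consist of the $r$-minimal path ending at $s(p_i)$, the edge $e''$ and the $s$-minimal path starting at $r(p_i)$. This leaves at most $2d^2$ breaks for each $i$.
\end{proof}

\begin{lemma}
\label{BD:periods}
Suppose that $\B$ has finite rank, that its ordering is consecutive, and that any two vertices in adjacent levels are joined by at least two edges. Then the period group of $S_\B$ is dense.
\end{lemma}

\begin{proof}
Let $n\ge2$, let $v$ be in $V_{n-1}$ and let $w$ be in $V_n$. Choose an edge $e$ from $v$ to $w$ whose successor $e'$ is parallel to it. List the paths in $E_{0,n-1}$ with range $v$ as $q_1<_r\dots<_rq_l$. Then $S_r(q_ie)=q_{i+1}e$ for $i<l$, and $S_r(q_le)=q_1e'$.

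So the horizontal trajectory starting on a left edge at the midpoint of $I_{q_1e}$ arrives at the midpoint of $I_{q_1e'}$, after a distance $\sum_i\nu_r(s(q_i))=\nu_r(v)$. It has come back to the same edge, higher by $\nu_s(w)$. Moving it slightly to the right and closing it with a vertical segment, we see that
\[
\gamma(v,w)=(\nu_r(v),-\nu_s(w))\in\Lambda .
\]

Now let $w'$ be in $V_{n+1}$, and let $h$ be the number of edges with range $w$. By the definition of a state,
\[
\gamma(w,w')-\sum_{r(e)=w}\gamma(s(e),w)=\bigl(0,\ h\nu_s(w)-\nu_s(w')\bigr).
\]
The second coordinate is positive, since $\nu_s(w')<\nu_s(w)$. It is at most $h\nu_s(w)\le\sum_{v\in V_{n-1}}\nu_s(v)$, which tends to $0$ as $n\to\infty$. So $\Lambda$ contains arbitrarily short non-zero vertical vectors. By symmetry, it contains arbitrarily short non-zero horizontal vectors as well.
\end{proof}

\begin{thm}
\label{BD:main}
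Let $\B$ be a diagram of finite rank with a consecutive ordering. Let $b_n\ge2$, for $n\ge1$, be integers with
\[
\sum_{n\ge1}\frac{\log b_n}{n^2}=\infty .
\]
Suppose that, in each of $E_n$ and $E_{1-n}$, every possible source is joined to every possible range by at least $b_n$ edges. Then, for every state, the flow on $S_\B$ is weakly mixing in almost every direction.
\end{thm}

\begin{proof}
Put $B_n=b_1\cdots b_n$ and $B_0=1$, and let $C$ bound $\nu_r$ and $\nu_s$ on $V_0$. By the definition of a state, $\nu_s\le C/B_n$ on $V_n$ and $\nu_r\le C/B_n$ on $V_{-n}$. In Theorem \ref{BD:breaks}, we may therefore take $n_j=n_j'=n$ whenever $B_{n-1}<C2^j\le B_n$. For large $n$, there are at least $\lfloor\log_2b_n\rfloor\ge\frac12\log_2b_n$ such values of $j$. By Lemma \ref{BD:count}, each contributes at least a constant multiple of $n^{-2}$ to the series in that theorem. So the series diverges. The periods are dense by Lemma \ref{BD:periods}, and Theorem \ref{sing:main} gives the result.
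\end{proof}

\begin{cor}
\label{BD:tele}
Every strongly simple bi-infinite Bratteli diagram of finite rank has a telescope such that, for every consecutive ordering and every state, the associated surface is weakly mixing in almost every direction.
\end{cor}

\begin{proof}
Telescope once so that any two vertices in adjacent levels are joined by at least two edges. Telescope again so that Theorem \ref{BD:main} applies with $b_n=2^n$.
\end{proof}

Telescoping changes neither the path space nor its two tail equivalence relations. So every pair of AF-algebras which comes from a strongly simple diagram of finite rank also comes from a surface that is weakly mixing in almost every direction.

\section{Chamanara's surfaces}
\label{Cha}

Let $b_n\ge2$, for $n\ge1$, be integers. Consider the diagram with one vertex at each level and $b_n$ edges in each of $E_n$ and $E_{1-n}$, with $\le_r$ equal to $\le_s$. Its surface $S(b)$ is the unit square with each pair of opposite edges glued by the adding machine with bases $b_1,b_2,\dots$. When all $b_n=2$, this is the surface of Chamanara \cite{Ch}, which is studied in section 11 of \cite{PT}.

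The horizontal and vertical flows on $S(b)$ are suspensions of an odometer, so they have pure point spectrum. The AF-algebra is stably isomorphic to the UHF-algebra of type $\prod_nb_n$. Its $K_0$-group is not finitely generated, so the surface has infinite genus by section 10 of \cite{PT}. The ordering is consecutive, and Theorem \ref{BD:main} gives the following.

\begin{cor}
\label{Cha:main}
If $\sum_nn^{-2}\log b_n=\infty$, then the flow on $S(b)$ is weakly mixing in almost every direction.
\end{cor}

For instance, $b_n=2^n$ gives a surface with the same AF-algebras as Chamanara's, and with isomorphic horizontal and vertical flows. By grouping the bases, every odometer occurs in this way.

\begin{rmk}
\label{Cha:gap}
When all $b_n=2$, the number $N(2^{-j})$ is of order $j$. Then $\sum_jN(2^{-j})^{-1}$ diverges but $\sum_jN(2^{-j})^{-2}$ does not, and Proposition \ref{sing:poly} does not apply. We do not prove that Chamanara's original surface is weakly mixing in almost every direction. This would follow if the exponent $2$ in Definition \ref{surf:thick} could be lowered to $1$. That exponent comes from the Cauchy--Schwarz inequality in Proposition \ref{energy:ineq}, and we do not know whether it is optimal.
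\end{rmk}

\section{Translation surfaces of finite genus}
\label{finite}

Finally, let $\omega$ be a non-zero holomorphic $1$-form on a compact Riemann surface, and let $S$ be the complement of its zeros. There are finitely many cone points, so $V(\varepsilon)=O(\varepsilon^2)$ and the singularities are sparse. A vector $\xi$ satisfies $\xi\cdot\Lambda\subseteq\Z$ exactly when the cohomology class of $\xi_1\operatorname{Re}\omega+\xi_2\operatorname{Im}\omega$ is integral. Theorem \ref{sing:main} thus contains the ergodicity of area in almost every direction, from \cite{KMS}, and the following theorem.

\begin{cor}[Arana-Herrera, Chaika and Forni \cite{ACF}]
The flow on a compact translation surface is weakly mixing in almost every direction if and only if the real span of $[\operatorname{Re}\omega]$ and $[\operatorname{Im}\omega]$ contains no non-zero integral class.
\end{cor}

In finite genus, \cite{PT} identifies the $K_0$-group of the foliation algebra of a typical surface with a first homology group, ordered by one coordinate of the period map. Theorem \ref{sing:main} shows what the two coordinates determine together. For any surface with sparse singularities, of finite or infinite genus, the eigenvalues of the flow along almost every $v$ are exactly the numbers $\xi\cdot v$ for which $\xi$ takes integer values on the periods of $H_1(S;\Z)$.

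\begin{thebibliography}{GLPS88}

\bibitem[ACF24]{ACF} F. Arana-Herrera, J. Chaika and G. Forni, \emph{Weak mixing in rational billiards}, arXiv:2410.11117.

\bibitem[AOW85]{AOW} P. Arnoux, D. Ornstein and B. Weiss, \emph{Cutting and stacking, interval exchanges and geometric models}, Israel J. Math. \textbf{50} (1985).

\bibitem[AD16]{AD} A. Avila and V. Delecroix, \emph{Weak mixing directions in non-arithmetic Veech surfaces}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[AF07]{AF} A. Avila and G. Forni, \emph{Weak mixing for interval exchange transformations and translation flows}, Ann. of Math. \textbf{165} (2007).

\bibitem[BL23]{BL} H. Bruin and O. Lukina, \emph{Rotated odometers}, J. London Math. Soc. \textbf{107} (2023).

\bibitem[Cha04]{Ch} R. Chamanara, \emph{Affine automorphism groups of surfaces of infinite type}, Contemp. Math. \textbf{355} (2004).

\bibitem[EM18]{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $SL(2,\R)$ action on moduli space}, Publ. Math. IH\'ES \textbf{127} (2018).

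\bibitem[EMM15]{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $SL(2,\R)$ action on moduli space}, Ann. of Math. \textbf{182} (2015).

\bibitem[For97]{Fo} G. Forni, \emph{Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus}, Ann. of Math. \textbf{146} (1997).

\bibitem[FM25]{FM} G. Forni and N. Moll, \emph{Cohomological equation for geodesic flows on flat surfaces}, preprint.

\bibitem[FS26]{FS} C. Fougeron and S. Schmidhuber, \emph{Rauzy--Veech induction for infinite-type interval exchange transformations}, arXiv:2606.30629.

\bibitem[GLPS88]{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. \textbf{76} (1988).

\bibitem[Hoo15]{Ho} W. P. Hooper, \emph{The invariant measures of some infinite interval exchange maps}, Geom. Topol. \textbf{19} (2015).

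\bibitem[KMS86]{KMS} S. Kerckhoff, H. Masur and J. Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. \textbf{124} (1986).

\bibitem[LT16]{LT} K. Lindsey and R. Trevi\~no, \emph{Infinite type flat surface models of ergodic systems}, Discrete Contin. Dyn. Syst. \textbf{36} (2016).

\bibitem[Mas92]{Ma} H. Masur, \emph{Hausdorff dimension of the set of nonergodic foliations of a quadratic differential}, Duke Math. J. \textbf{66} (1992).

\bibitem[Ope26a]{OA1} OpenAI, \emph{Ergodicity of triangular billiards with an irrational angle}, preprint, September 2026, github.com/openai/math.

\bibitem[Ope26b]{OA2} OpenAI, \emph{Weak mixing of triangular billiards with an irrational angle}, preprint, October 2026, github.com/openai/math.

\bibitem[PU05]{PU} L. Pestov and G. Uhlmann, \emph{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. \textbf{161} (2005).

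\bibitem[PT22]{PT} I. F. Putnam and R. Trevi\~no, \emph{Bratteli diagrams, translation flows and their $C^*$-algebras}, arXiv:2205.01537.

\bibitem[Tre14]{Tr} R. Trevi\~no, \emph{On the ergodicity of flat surfaces of finite area}, Geom. Funct. Anal. \textbf{24} (2014).

\end{thebibliography}

\end{document}
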